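\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\id}{\mathrm{id}}

\title{The 5-sphere is universal for Gromov's question\\ on the number of triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov asked whether a fixed manifold has at most $C^N$ triangulations with $N$ facets. We prove that the answer is the same for all triangulable manifolds of dimension at least five, for integral homology 3-spheres, and for the graph problem of Gromov and Nabutovsky with integer coefficients. A positive answer for $S^5$ implies one for every compact manifold of every dimension. We also prove that, for each $d\ge3$, the bound $C^N$ holds for $S^d$ if and only if some sequence of subcubic graphs on $n$ vertices needs order $n\log n$ facets to be embedded in the 1-skeleton of a triangulated $d$-sphere. The question itself is not decided here.
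\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the number $t(M,N)$ of triangulations of a manifold $M$ with at most $N$ facets. For the 2-sphere it grows exponentially, by the work of Tutte \cite{Tutte}. In higher dimensions an exponential bound is what the partition function of simplicial quantum gravity needs in order to converge \cite{ADJ}. Gromov \cite{Gromov} asked whether such a bound holds for every fixed $M$. The published upper bounds in dimensions $d\ge3$ have the form $N^{cN}$ \cite{Riv,CP}.

Earlier work has followed two lines. The first proves exponential bounds for special classes: locally constructible triangulations \cite{DJ,BZ}, their extension in \cite{BP}, and geometric triangulations of bounded geometry \cite{AB}. The second looks for the core of the problem. Collet, Eckmann and Younan \cite{CEY} reduced the case of the 3-ball to the counting of \emph{nuclei}. Durhuus and Pavelka \cite{DP} added one-vertex triangulations and special spines to the list of equivalent problems. These reductions concern only $S^3$ and the 3-ball.

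Gromov expected a much wider principle. He suggested in \cite{Gromov} that the essential part of the problem is a question about graphs, which he posed with Nabutovsky: are there only exponentially many cubic graphs in which the cycles of length at most $L$ normally generate $\pi_1$ or, in a variant, generate $H_1$? The closest result to ours is due to Adiprasito, Lackenby, Souto and Yashfe \cite{ALSY}. For a \emph{field} $\F$, they show that the homological variant is equivalent to counting all combinatorial $d$-manifolds with $H_1(\,\cdot\,;\F)=0$. The topology is not fixed in that count, so their theorem does not say whether two given manifolds have the same answer.

We prove two results. The first, Theorem~\ref{t:universal}, establishes the principle for each fixed manifold of dimension at least five. It says that
\begin{quote}\em
up to exponential factors and a linear change of $N$, the function $t(M,N)$ is the same for all triangulable manifolds $M$ of dimension at least five. It agrees with the number of triangulated integral homology 3-spheres, and with the number of cubic graphs whose short cycles generate $H_1(\,\cdot\,;\Z)$. It dominates $t(M',N)$ for every compact manifold $M'$ of any dimension.
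\end{quote}
For instance, an exponential bound for $S^5$ would bound the triangulations of all simply connected 4-manifolds taken together. A counterexample on any one manifold would make every triangulable manifold of dimension at least five a counterexample. As in \cite{ALSY}, a triangulation of $M$ is any simplicial complex homeomorphic to $M$. The ones we construct for this theorem need not be piecewise linear (PL), and we do not know whether the PL version holds.

The second result, Theorem~\ref{t:dual}, replaces counting by an extremal problem. It holds for each $d\ge3$, both for PL and for general triangulations, so it covers the physical cases $S^3$ and $S^4$. Let $\eta(N)$ be the largest entropy per facet attained by $d$-spheres with at most $N$ facets. Let $F(n)$ be the number of facets that a $d$-sphere needs, in the worst case, for its 1-skeleton to contain a subdivision of a given graph with $n$ vertices and degrees at most three. Then
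\[
c\,\frac{n\log n}{\eta(n^2)}\ \le\ F(n)\ \le\ C\,\frac{n\log n}{\eta(\sqrt n)} .
\]
The left inequality is a simple count. The right one says that any abundance of spheres can be converted into a saving for \emph{every} graph. Thus a lower bound for one sequence of graphs, by whatever method, bounds the number of all triangulations.

We do not prove or disprove the exponential bound. The two theorems are unconditional, and they are combined in Theorem~\ref{t:main}.

\subsection{The method}

The dual graph of a triangulation comes with many cycles of small total length, which generate its homology up to that of the manifold. To build a homology sphere one needs a \emph{basis}. Over a field one discards the superfluous cycles. Over $\Z$ this fails: the classes $2z$ and $3z$ generate $\Z z$, but neither does so alone. One has to form combinations, and Gaussian elimination is far too expensive.

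The main new step, in Sect.~\ref{s:arith}, produces a basis with a linear number of additions. In Sect.~\ref{s:part1} these additions are carried out by 2-cells, on a scaffold that creates no homology of its own. The resulting acyclic complex is thickened to a homology 3-sphere, and the double suspension theorem leads from there to any manifold of dimension at least five.

In Sect.~\ref{s:part2} we read a triangulated sphere as a device that permutes wires. A large family of spheres gives a large family of permutations, and connected sums compose them. A theorem on products of conjugates in the alternating group then gives all permutations.

\subsection{Comparison with 2d}

On the 2-sphere the cycles around the vertices, with one omitted, already form a basis of the homology of the dual graph. The difficulty treated in Sect.~\ref{s:arith} therefore does not arise. Part II has no analogue either, since wires cannot cross. In 2d the exponential bound comes from planarity, which excludes some graphs altogether. For $d\ge3$ every graph embeds, and Theorem~\ref{t:dual} shows that what replaces planarity is the \emph{price} of an embedding.

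\section{Definitions and notation}\label{s:def}

\subsection{Triangulations and their growth}

Manifolds are compact and connected, and may have boundary. Homology has integer coefficients, and logarithms are to base 2. Triangulations and graphs are counted up to isomorphism. Constants may depend on the dimensions, on a fixed manifold, and on the parameters $k$ and $L$, but never on the sizes $n$ and $N$.

The \emph{dual graph} of a triangulated $d$-manifold has a vertex for each facet and an edge for each interior $(d-1)$-face. In intermediate steps we allow complexes of simplices glued along faces that are not simplicial complexes. Two barycentric subdivisions repair this. They multiply the number of facets by a constant, subdivide the old 1-skeleton, and keep the old dual graph as a minor.

Besides $t(M,N)$ we use three counting functions:
\begin{itemize}
\item $h(N)$ counts triangulated integral homology 3-spheres with at most $N$ tetrahedra.
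\item $g_L(N)$ counts connected cubic graphs with at most $N$ vertices in which the cycles of length at most $L$ generate $H_1$.
\item $u_d(N)$ counts all triangulated $d$-manifolds with at most $N$ facets whose $H_1$ can be generated by $\sqrt N$ elements.
\end{itemize}
For nondecreasing functions, write $f\preceq g$ if there is a $C$ with $f(N)\le C^Ng(CN)$ for all large $N$. Write $f\approx g$ if also $g\preceq f$. If $f\preceq g$ and $g$ is exponentially bounded, or is $N^{o(N)}$, then so is $f$.

\begin{lemma}\label{l:count}
A graph with $q$ edges has at most $3^q$ connected minors with an edge. A graph with $N$ vertices is the dual graph of at most $C^N$ triangulated $d$-manifolds.
\end{lemma}
\begin{proof}
Each edge is kept, deleted or contracted, which proves the first claim. In a manifold, the facets containing a given face are connected through $(d-1)$-faces containing it. So the complex is determined by the gluings of its facets along $(d-1)$-faces, and there are boundedly many choices for each dual edge.
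\end{proof}

The next fact is standard; see \cite{RS} for PL topology.

\begin{lemma}\label{l:extend}
Let $V$ be a PL manifold and $K$ a PL triangulation of $\partial V$. Suppose we are given disjoint, properly embedded PL arcs in $V$ that end at vertices of $K$. Then $K$ extends to a PL triangulation of $V$ whose 1-skeleton contains the arcs.
\end{lemma}
\begin{proof}
Take a collar $\partial V\times[0,1]$ in which the arcs are vertical. Triangulate the rest of $V$ so that the arcs are subcomplexes and $\partial V\times\{1\}$ carries a subdivision of $K$. Then cone off the cells $\sigma\times[0,1]$, $\sigma\in K$, from interior points, in order of increasing dimension.
\end{proof}

\subsection{Sparse complexes and ladders}

\begin{definition}
A \emph{$k$-complex} is a finite connected graph of degree at most $k$, with discs attached along nonconstant closed walks that together traverse each edge at most $k$ times. Loops and multiple edges are allowed. Its \emph{size} is its number of vertices.
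\end{definition}

A $k$-complex of size $n$ has $O(n)$ edges and discs, although a single disc may be long. It can be subdivided into a simplicial complex with $O(n)$ vertices and with degree bounded in terms of $k$. Indeed, cut each disc into triangles by a zigzag, or cone it off if it has fewer than three sides, and then subdivide barycentrically twice.

A \emph{contour} of a tree is a closed walk that traverses each edge twice. Let $w$ be a walk in a complex, and mark $q$ of its visits in order, with repetitions allowed. To attach a \emph{ladder} along $w$, add a new path $x_1,\dots,x_q$ and a \emph{rung} from each $x_i$ to the $i$-th marked vertex. For each $i<q$, add a disc bounded by the edge $x_ix_{i+1}$, two rungs, and the part of $w$ between them. A ladder is a mapping cylinder, so the new complex deformation retracts to the old one.

\section{Some arithmetic considerations: Bases of linear complexity}\label{s:arith}

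This section uses no topology.

A \emph{circuit} is an acyclic directed graph with in- and out-degrees at most three and with a sign on each arrow. Some sources are declared inputs and some sinks outputs. The value of a node other than an input is the signed sum of the values of its predecessors. The size of a circuit is its number of nodes.

A circuit computes an integer matrix whose entries are signed counts of paths. Reversing the arrows computes the transpose. By the Lindstr\"om--Gessel--Viennot lemma, each minor is a signed count of systems of disjoint paths, and such a system is determined by its set of arrows. This gives a form of Morgenstern's bound \cite{Mor}:
\begin{equation}\label{e:mor}
\text{the minors of a matrix with a circuit of size $s$ are at most $8^s$ in absolute value.}
\end{equation}

\begin{lemma}\label{l:codes}
There are an integer $c$ and a number $\delta_0>0$ with the following property. For each power of two $a$ there are integer $ca\times a$ matrices $P_0,Q_0$, with circuits of size $O(a)$, such that over every field and for all nonzero vectors $u,v$ we have $(P_0u)_i(Q_0v)_i\ne0$ for at least a fraction $\delta_0$ of the indices $i$.
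\end{lemma}

The proof is deferred to the end of the section. The matrices $P_0\otimes P_0$ and $Q_0\otimes Q_0$ have circuits of size $O(a^2)$, and they have the same property with $\delta=\delta_0^2$. To see this, regard $u$ and $v$ as $a\times a$ arrays and pick a nonzero column in each. For at least a fraction $\delta_0$ of the $i$, row $i$ is nonzero in both $P_0u$ and $Q_0v$. Now apply the lemma to each such pair of rows.

For an integer vector $x$ put $\|x\|=\sum_i\log(1+|x_i|)$. This quantity is subadditive. We write $\mathbf e_j$ for a unit vector.

\begin{proposition}\label{p:basis}
Let $n=a^2$ and $1\le r\le m\le n$. Let $A$ be an integer $r\times m$ matrix with $A\Z^m=\Z^r$ and $\sum|A_{ij}|\le kn$. Let $P$ consist of any $m$ columns of $P_0\otimes P_0$, and $Q$ of any $r$ columns of $Q_0\otimes Q_0$. Then there are integer vectors $y,\varphi,\xi$, integers $\alpha,\beta$ and an index $j$ with
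\[
\|y\|+\|\varphi\|+\|\xi\|+\|(\alpha,\beta)\|=O(n),
\]
such that the $m\times r$ matrix
\begin{equation}\label{e:B}
B=P^T\diag(y)\,Q+(\alpha\mathbf e_j+\beta\xi)\varphi^T
\end{equation}
satisfies $\det(AB)=\pm1$.
\end{proposition}

We need two ways of avoiding residues. The first is Iwaniec's bound for Jacobsthal's function \cite{Iw}: the longest run of consecutive integers, each divisible by one of $\omega\ge2$ given primes, has length $O(\omega^2\log^2\omega)$. With the Chinese remainder theorem it gives:
\begin{quote}
(J) If one residue is forbidden modulo each of $\omega\ge1$ primes, then some integer between $0$ and $O(\omega^3)$ avoids all of them.
\end{quote}
The second is elementary.

\begin{lemma}\label{l:crt}
Let $D\neq0$ be an integer. For each prime $p\mid D$ let a nonzero linear form on $\F_p^q$ be given. Then there is an $x\in\Z^q$ with $\|x\|\le\log|D|$ at which none of the forms vanishes.
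\end{lemma}
\begin{proof}
Assign each $p$ to the last index at which its form has a nonzero coefficient. Choose $x_1,x_2,\dots$ in turn. The entry $x_i$ has to avoid one residue modulo each prime assigned to $i$. It can therefore be taken nonnegative and smaller than the product of these primes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:basis}]
Put $R=R(y)=AP^T\diag(y)Q$. The matrices $AP^T$ and $Q$ have circuits of size $O(n)$. By \eqref{e:mor} and the Cauchy--Binet formula, there is a $C_0\ge1$ such that
\begin{equation}\label{e:minors}
\text{every minor of $R(y)$ is at most $2^{C_0n+\|y\|}$ in absolute value.}
\end{equation}
Let $\kappa_p$ be the corank of $R$ modulo the prime $p$. Then $p^{\kappa_p}$ divides $\det R$.

We change $y$ by a sequence of \emph{moves}. A move adds an integer $z$ to one entry $y_i$. This adds $z(Ap_i)q_i^T$ to $R$, where $p_i^T$ and $q_i^T$ are the $i$-th rows of $P$ and $Q$. It changes each $\kappa_p$ by at most one.

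If $\kappa_p>0$, choose nonzero vectors $u,v$ over $\F_p$ with $u^TR=0$ and $Rv=0$. Call $i$ \emph{good for $p$} if $u^TAp_i\ne0$ and $q_i^Tv\ne0$. Since $A$ is onto modulo $p$, we have $A^Tu\ne0$. Hence at least a fraction $\delta$ of the indices are good for $p$. We use two facts.
\begin{itemize}
\item[(a)] If $i$ is good for $p$ and $z\not\equiv0\pmod p$, then the move lowers $\kappa_p$. Indeed, $Ap_i$ is outside the column space of $R$, and $q_i^T$ is outside its row space.
\item[(b)] For any $i$ and $p$, the move raises $\kappa_p$ for at most one residue of $z$. Indeed, a minor of order $r-\kappa_p$ that is nonzero modulo $p$ is an affine function of $z$ that does not vanish at $z=0$.
\end{itemize}

\emph{Step 1: An odd determinant.} Start from $y=0$. By (a), $r$ moves with $z=1$ make $\kappa_2=0$. At this point $\|y\|\le n$.

\emph{Step 2: All coranks at most one.} Let $\ell$ run down through the powers of two smaller than $r$. Phase $\ell$ starts with $\kappa_p\le2\ell$ for all $p$, and it will end with $\kappa_p\le\ell$ for all $p$. Throughout, $\det R$ stays odd and hence nonzero. Consider
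\[
\Omega=\sum_{p:\ \kappa_p>\ell}2^{\kappa_p-\ell}.
\]
While $\Omega>0$, averaging gives an index $i$ such that the primes for which it is good contribute at least $\delta\Omega$ to this sum. Make a move at $i$, with $z$ chosen by (J) as follows. For each prime with $\kappa_p\ge\ell$, avoid the residue $0$ if $i$ is good for $p$, and avoid the residue in (b) otherwise. For $p=2$, avoid the residue in (b). No new term enters $\Omega$, no term grows, and the good terms are at least halved. So $\Omega$ is multiplied by at most $1-\delta/2$.

We now bound the cost. Fix $K\ge2$ and put $\Lambda=(C_0+K)n$. As long as $\|y\|\le Kn$, we have $\log|\det R|\le\Lambda$ by \eqref{e:minors}. Then at most $\Lambda/\ell$ primes have $\kappa_p\ge\ell$. Consequently each move of phase $\ell$ raises $\|y\|$ by $O(\log(2\Lambda/\ell))$. The phase starts with $\Omega\le\Lambda2^\ell$ and ends when $\Omega<1$, so it has $O(\ell+\log\Lambda)$ moves. Up to and including the first move, if any, that takes $\|y\|$ above $Kn$, we therefore have
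\[
\|y\|\le n+O\Bigl(\sum_\ell(\ell+\log\Lambda)\log\frac{2\Lambda}\ell\Bigr)
=O\Bigl(n\log\frac{2\Lambda}n+\log^3(2\Lambda)\Bigr)=O(n\log^3K).
\]
The implied constants do not depend on $K$. For a large constant $K$ the right side is less than $Kn$, so there is no such move. All phases are thus completed with $\|y\|\le Kn$.

\emph{Step 3: Determinant one.} Let $D=\det R$. If $D=\pm1$, take $\varphi=0$ and the other data zero. Otherwise $\adj R$ is nonzero modulo each $p\mid D$, because $\kappa_p=1$. Lemma~\ref{l:crt} gives a vector $\varphi$ with $\|\varphi\|=O(n)$ and $\varphi^T\adj R\not\equiv0$ modulo each such $p$. Divide $\varphi$ by the greatest common divisor of its entries. Then $\varphi^T\adj R$ is nonzero modulo \emph{every} prime, since $\adj R$ is invertible modulo the primes that do not divide $D$. As $A$ is onto, the row vector
\[
b^T=\varphi^T(\adj R)A
\]
is also nonzero modulo every prime. Its entries are at most $2^{O(n)}$ in absolute value, by \eqref{e:minors}.

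Choose $j$ with $b_j\ne0$. Lemma~\ref{l:crt} gives $\xi$ with $\|\xi\|=O(n)$ such that $b^T\xi$ is coprime to $b_j$. So there are integers $\alpha,\beta$, at most $2^{O(n)}$ in absolute value, with $\alpha b_j+\beta\,b^T\xi=1-D$. The formula for the determinant of a rank-one perturbation now gives
\[
\det(AB)=D+\varphi^T(\adj R)A(\alpha\mathbf e_j+\beta\xi)=1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:codes}]
We use the recursion behind Spielman's linear-time codes \cite{Spi} and two standard properties of expanders \cite{HLW}. Write $\wt$ for the number of nonzero entries.

First, there are a constant $\gamma\in(0,1)$ and, for each even $a$, a $0/1$ matrix $H_a$ of format $(a/2)\times a$, with boundedly many ones per column and the following property. For each set $S$ of at most $\gamma a$ columns, at least $|S|$ rows have exactly one 1 in $S$. Over any field it follows that $\wt(H_ax)\ge\wt(x)$ whenever $\wt(x)\le\gamma a$.

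Define $4a\times a$ matrices by $E_1x=(x,x,x,x)$ and
\[
E_ax=(x,\ w,\ H_{2a}w),\qquad w=E_{a/2}H_ax .
\]
They have circuits of size $O(a)$. We claim that $\wt(E_ax)\ge\gamma a$ for $x\ne0$. This is clear if $\wt(x)>\gamma a$. Otherwise $H_ax\neq0$, so $\wt(w)\ge\gamma a/2$ by induction. Then either $\wt(w)>\gamma a$, or $\wt(H_{2a}w)\ge\wt(w)$. The claim follows in both cases.

Second, there is a regular bipartite multigraph of constant degree, with $4a$ vertices on each side, in which any two sets of at least $\gamma a$ vertices on opposite sides are joined by at least a fraction $\gamma^2/32$ of the edges. Label each side by the rows of $E_a$. For each edge, give $P_0$ the row at its left end and $Q_0$ the row at its right end.
\end{proof}

\section{Part I: Reducing any manifold to the 5-sphere}\label{s:part1}

We pass from a triangulation to a complex with $H_1=0$, then to an acyclic complex, then to a homology 3-sphere, and finally to a prescribed manifold. Each step multiplies the size by a constant and keeps the previous graph as a minor.

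\subsection{Removing the homology of the manifold}

\begin{lemma}\label{l:kill}
Let $d\ge2$, and let $X$ be one of the triangulations counted by $u_d(N)$. Its dual graph $G$ is a subgraph of a $k$-complex of size $O(N)$ with $H_1=0$, where $k$ depends only on $d$.
\end{lemma}
\begin{proof}
Attach a disc to $G$ along the cycle around each interior $(d-2)$-face. The resulting complex $X^*$ is a $(d+1)$-complex in the sense of Sect.~\ref{s:def}. It is a deformation retract of the interior of $X$ with the $(d-3)$-skeleton removed. By Alexander--Lefschetz duality, removing a closed subpolyhedron of codimension at least three from a manifold does not change $H_1$. Hence $H_1(X^*)\cong H_1(X)$. Call this group $H$.

Fix a spanning tree $T$ of $G$. The edges outside $T$ generate $H$. Each of them occurs at most $d$ times in the relations, so by Hadamard's inequality all minors of the relation matrix are at most $2^{O(N)}$ in absolute value.

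We select a few of these edges that still generate $H$. Take at most $\sqrt N$ edges that span $H\otimes\mathbb Q$. The quotient of $H$ by them is finite. Its order divides a nonzero minor, so it is at most $2^{O(N)}$. For each prime $p\le N^{1/4}$, add at most $\sqrt N$ edges that span $H\otimes\F_p$. The order of the remaining quotient has only prime factors larger than $N^{1/4}$. Each further edge that is nonzero in the quotient therefore divides its order by more than $N^{1/4}$. Altogether $s=O(N/\log N)$ edges generate $H$.

It remains to kill these $s$ classes without using any edge too often. Number the chosen edges in binary. Attach a ladder along a contour of $T$, with one rung for each of their $2s$ endpoints. Label each vertex of the new path by its endpoint.

Then perform a radix sort. For each binary digit in turn, attach a ladder along a walk that runs over the most recent path forward, back, and forward again. On the first pass mark the vertices whose edge number has digit 0, and on the third pass those with digit 1. Labels are passed along the rungs. After $\lceil\log s\rceil$ rounds, the two endpoints of each chosen edge are neighbours on the last path.

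Attach a disc along each chosen edge, its two columns of rungs, and the edge of the last path between them. The union of $T$ and the ladders is contractible, so this disc kills the class of the chosen edge. Degrees and traversals are bounded, and the size is $O(N+s\log s)=O(N)$.
\end{proof}

\subsection{From generators to a basis}

\begin{proposition}\label{p:acyclic}
Let $G$ be the graph of a $k$-complex of size $N$ with $H_1=0$. Then $G$ is a subgraph of an acyclic $k'$-complex of size $O(N)$, where $k'$ depends only on $k$.
\end{proposition}
\begin{proof}
Fix a spanning tree $T$ of $G$. The edges outside $T$ identify $H_1(G)$ with $\Z^r$, and we may assume $r\ge1$. Let $z_1,\dots,z_m$ be the attaching walks of the discs, numbered so that a contour of $T$ visits their starting points in order. Their classes are the columns of a matrix $A$, which is onto. Choose a power of two $a$ such that $n=a^2$ is at least $m$ and at least the number of edges of $G$, with $n=O(N)$. Then $\sum|A_{ij}|\le kn$, and Proposition~\ref{p:basis} applies. We discard the discs and replace them by the columns of $AB$.

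Say that a circuit is \emph{laid out} on a complex if its nodes are placed on vertices, boundedly many on each, so that every arrow joins equal or adjacent vertices.

\emph{The scaffold.} Let $J$ be a path with $ca$ vertices. There is a connected graph $Z\supset J$, of bounded degree and with $O(a)$ vertices, on which the circuits for $P_0$ and $Q_0$ are both laid out with their $i$-th inputs and $i$-th outputs at the $i$-th vertex of $J$. To obtain it, take the two circuits and $J$, make these identifications, and add a path through all vertices.

The graph $Z$ has $O(a)$ fundamental cycles with respect to a spanning tree. In the square complex $Z\times J$, attach one disc for each of them, placing boundedly many on each level $Z\times\{j\}$. The result is contractible. Do the same with $J\times Z$, and glue the two complexes along the grid $J\times J$. We obtain a contractible complex $W$ of size $O(n)$, with bounded degrees and traversals.

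\emph{The circuit.} Using first the levels $Z\times\{j\}$ and then the levels $\{i\}\times Z$, we can lay out $P_0\otimes P_0$ and $Q_0\otimes Q_0$ on $W$, with all inputs and outputs on the grid. Their transposes are laid out by reversing arrows. Let the $m$ columns of $P$ be consecutive vertices of a path $\pi$ in the $a\times a$ input grid, and choose any $r$ columns for $Q$. Take $B$ from Proposition~\ref{p:basis}. By \eqref{e:B},
\[
B^Tx=Q^T\diag(y)Px+\varphi\,(\alpha x_j+\beta\,\xi^Tx).
\]

To multiply a value $v$ by an integer $q$ at a vertex, attach there a pendant path of length $O(1+\log(1+|q|))$. Carry $v$ to its far end. On the way back compute $qv$ by Horner's rule, with steps $w\mapsto2w+\varepsilon v$, where $\varepsilon\in\{0,\pm1\}$. Summing one value per vertex, or sending one value to all vertices, is done along a spanning tree of $W$ with boundedly many nodes per vertex.

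Thus $B^T$ has a circuit laid out on $W$ with pendant paths added, and with its inputs on $\pi$. The bound in Proposition~\ref{p:basis} shows that these paths have total length $O(n)$. There are boundedly many of them at each vertex. We keep the name $W$ for the enlarged complex, which is still contractible.

\emph{The cells.} Attach a ladder to $G$ along the contour of $T$, marking the starting points of $z_1,\dots,z_m$. Identify its new path with $\pi\subset W$. The union $U$ of $T$, the ladder and $W$ is contractible. So $G\cup U$ is homotopy equivalent to $G$.

For each node $\nu$ of the circuit, in topological order, add a loop $\lambda_\nu$ at its vertex and one disc. If $\nu$ is the $i$-th input, the disc equates $\lambda_\nu$ with $z_i$, carried along the $i$-th rung. Otherwise it equates $\lambda_\nu$ with the product of the loops at the predecessors of $\nu$. Each of these loops is raised to the sign of its arrow and carried along the corresponding edge, if there is one. Each new loop occurs exactly once in its own disc, so these additions do not change the homotopy type. The class of $\lambda_\nu$ in $H_1(G)$ is the value of $\nu$ on the inputs $[z_1],\dots,[z_m]$.

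The $r$ output loops therefore represent the columns of $AB$, which form a basis of $\Z^r$. Attach a disc along each of them. The result is acyclic. It has size $O(n)$, and its degrees and traversals are bounded.
\end{proof}

\subsection{From acyclic complexes to manifolds}

The next step is the familiar passage to the boundary of a four-dimensional thickening. It is close to the construction in \cite{ALSY}; we include a proof for integer coefficients.

\begin{lemma}\label{l:sphere}
The graph of an acyclic $k$-complex of size $N$ is a minor of the dual graph of a triangulated integral homology 3-sphere with $O(N)$ tetrahedra.
\end{lemma}
\begin{proof}
After subdivision the complex is a simplicial complex $K$ of bounded degree. The boundaries of its triangles form a basis of $H_1$ of its 1-skeleton.

For each vertex $v$ take an oriented 3-sphere, and remove from it one open ball for each edge at $v$. For each edge $e$, glue the two corresponding boundary spheres by an orientation-reversing map, and call the common sphere $S_e$. The resulting closed oriented manifold $Y$ has the same $H_1$ as the 1-skeleton of $K$.

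On $S_e$ choose disjoint discs, one for each triangle containing $e$. In the piece belonging to $v$, join the two discs of each triangle at $v$ by a tube, keeping the tubes disjoint. The three tubes of a triangle form a solid torus, and the cores of these solid tori form a basis of $H_1(Y)$.

Let $E$ be the exterior of the solid tori. The map $H_2(Y)\to H_2(Y,E)$ records intersection numbers with the cores, so it is onto by Poincar\'e duality. Hence $H_1(E)\to H_1(Y)$ is an isomorphism. Fill each boundary torus of $E$ along a curve that meets its meridian once. These curves form a basis of $H_1(E)$, so we obtain a homology sphere.

It remains to triangulate. For each $j$, fix a triangulated 2-sphere with $j$ disjoint marked triangles, and use it for every $S_e$ that carries $j$ discs. Triangulate each tube wall as an annulus with six triangles. The data at a vertex $v$ are its link, the assignment of triangles to discs, and the orientations of the spheres $S_e$. They range over a finite set. For each possibility fix the tubes and their walls once and for all, and triangulate the exterior piece by Lemma~\ref{l:extend}. Each boundary torus has eighteen triangles, so finitely many triangulated solid tori suffice for the fillings.

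The total number of tetrahedra is $O(N)$. The piece at each vertex is connected, and the pieces at adjacent vertices share a triangle. This gives the required minor.
\end{proof}

\begin{lemma}\label{l:target}
There is an absolute constant $L_0$ with the following property. Let $\Sigma$ be a triangulated integral homology 3-sphere with $N$ tetrahedra. Its dual graph is a minor of each of the following:
\begin{enumerate}
\item[(i)] a graph counted by $g_{L_0}(O(N))$;
\item[(ii)] the dual graph of a triangulation of $M$ with $O(N)$ facets, for any fixed triangulable manifold $M$ of dimension $d\ge5$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The dual 2-complex of $\Sigma$ is a 4-complex with $H_1=0$. Subdivide it as in Sect.~\ref{s:def}. All degrees then lie between 3 and an absolute constant. In the 1-skeleton, replace each vertex of degree $j$ by a cycle of length $j$. The graph becomes cubic. Its $H_1$ is generated by these cycles and by lifts of the triangles, all of which have bounded length.

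(ii) The join $\Sigma*\partial\Delta^{d-3}$ is the $(d-3)$-fold suspension of $\Sigma$. By the double suspension theorem of Cannon and Edwards \cite{Can}, it is homeomorphic to $S^d$. The facets obtained by joining $\Sigma$ with one fixed facet of $\partial\Delta^{d-3}$ span a copy of the dual graph of $\Sigma$.

Subdivide a facet outside this copy, leaving its boundary unchanged, so that a $d$-simplex lies in its interior. Do the same in a fixed triangulation of $M$. Remove the interiors of the two simplices and identify their boundaries. The simplices are locally flat, so the complement in $S^d$ is a ball by the generalized Schoenflies theorem \cite{Bro}. The result is therefore homeomorphic to $M$.
\end{proof}

\begin{theorem}\label{t:universal}
Let $M$ be a triangulable manifold of dimension at least five, and let $L\ge L_0$. Then
\[
t(M,\cdot)\ \approx\ t(S^5,\cdot)\ \approx\ h\ \approx\ g_L .
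\]
Moreover $u_d\preceq t(M,\cdot)$ for every $d\ge2$. In particular $t(M',\cdot)\preceq t(M,\cdot)$ for every manifold $M'$ of dimension at least two.
\end{theorem}
\begin{proof}
By Lemma~\ref{l:kill}, Proposition~\ref{p:acyclic} and Lemma~\ref{l:sphere}, the dual graph of a triangulation counted by $u_d(N)$ is a minor of the dual graph of one counted by $h(O(N))$. Lemma~\ref{l:count} gives $u_d\preceq h$.

Attaching discs to all cycles of length at most $L$ turns a graph counted by $g_L$ into a $k$-complex with $H_1=0$, where $k$ depends only on $L$. So $g_L\preceq h$ in the same way.

Lemmas~\ref{l:target} and~\ref{l:count} give $h\preceq g_{L_0}\le g_L$ and $h\preceq t(M,\cdot)$. Finally, if $M'$ has dimension $d$, then $t(M',N)\le u_d(N)$ for all large $N$. This applies in particular to $M'=M$, and all the assertions follow.
\end{proof}

\section{Part II: Trading entropy for embeddings}\label{s:part2}

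Fix $d\ge3$. In this part, \emph{sphere} means either any triangulation of $S^d$ or, consistently throughout, any PL triangulation of the standard PL sphere. Our operations are PL subdivisions and connected sums along locally flat balls, and they preserve both classes.

Let $s(n)$ be the number of spheres with exactly $n$ facets, and put
\[
\eta(N)=\max\Bigl\{1,\ \max_{n\le N}\tfrac1n\log s(n)\Bigr\}.
\]
A graph is \emph{subcubic} if its degrees are at most three. Let $F(n)$ be the least number such that every subcubic graph on $n$ vertices has a subdivision in the 1-skeleton of some sphere with at most $F(n)$ facets.

\subsection{Routings and wirings}

We realize permutations in two ways. The first is easy to construct, and the second is easy to compose.

\begin{definition}
A \emph{$k$-routing} of $\sigma\in\Sym(r)$ in a sphere consists of two walks in the dual graph, the \emph{rails}, and $r$ further walks, the \emph{wires}. On each rail $r$ visits are marked and numbered in order, with repetitions allowed. The $i$-th wire goes from mark $i$ of the first rail to mark $\sigma(i)$ of the second. All these walks together visit each facet at most $k$ times.
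\end{definition}

A \emph{tube} is a locally flat subcomplex $\Delta^{d-1}\times[0,\ell]$ with the standard staircase triangulation of a product. Its \emph{rail} is the path $\{p\}\times[0,\ell]$, where $p$ is the first vertex of $\Delta^{d-1}$.

\begin{definition}
A \emph{wiring} of $\sigma\in\Sym(r)$ is a sphere with two disjoint tubes and $r$ disjoint edge paths. On each rail $r$ distinct interior vertices are marked and numbered in order. The $i$-th path joins mark $i$ of the first rail to mark $\sigma(i)$ of the second, and otherwise avoids the tubes.
\end{definition}

\begin{lemma}\label{l:draw}
If $\sigma$ has a $k$-routing in a sphere with $N$ facets, then it has a wiring with $O(N)$ facets.
\end{lemma}
\begin{proof}
Fix a triangulation of $\Delta^{d-1}$ that leaves the boundary unsubdivided and contains $2k$ disjoint interior $(d-1)$-simplices, the \emph{windows}. Copy it to every $(d-1)$-face, using an ordering of the vertices of the sphere. Give each crossing of a face by a walk its own window. If the walk is a rail, order the vertices of the window so that, with the direction of crossing, they define a fixed orientation of the sphere.

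Now work inside one facet. For each visit of a rail, embed a copy of $\Delta^{d-1}\times[0,2k+1]$ as a thickened arc from the entry window to the exit window, respecting the vertex orders. The orientation convention makes this possible. At the beginning or end of a rail, the corresponding end lies inside the facet. Put the marks of this visit, in order, at interior integer points.

For each visit of a wire, draw an arc between the appropriate marks or vertices of windows. As $d\ge3$, the thickened arcs can be taken disjoint, their complement is connected, and the wire arcs can be drawn disjointly in it. Triangulate this complement by Lemma~\ref{l:extend}.

The data in a facet range over a finite set that depends only on $d$ and $k$. Making one choice for each possibility gives boundedly many simplices per facet. The pieces fit together to form a wiring.
\end{proof}

\begin{lemma}\label{l:compose}
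If $\sigma_1,\dots,\sigma_q\in\Sym(r)$ have wirings with $N$ facets in total, then $\sigma_q\cdots\sigma_1$ has a wiring with $O(N)$ facets. The constant does not depend on $q$.
\end{lemma}
\begin{proof}
Consider the second tube of one wiring, of length $\ell$, and the first tube of the next, of length $\ell'$. Take a square whose bottom and top sides are subdivided like the two rails. Triangulate it with $\ell+\ell'$ triangles, using new edges that go from bottom to top. Since the marks are in order, we can arrange that marks with equal numbers are joined by an edge.

Remove the interiors of the two tubes, and insert between their boundaries the cylinder
\[
(\partial\Delta^{d-1}\times\text{square})\ \cup\ (\Delta^{d-1}\times\text{the two vertical sides}).
\]
Triangulate it by the staircase rule. It has $O(\ell+\ell')$ facets. This operation is a connected sum, and the edges $\{p\}\times(\text{edge between equal marks})$ join the paths of the two wirings.

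Do this for all consecutive pairs. Each tube is used at most once, so $O(N)$ facets are added in total.
\end{proof}

\subsection{A supply of permutations}

We order $[a]\times[a]$ lexicographically, row by row. The direct sum $\sigma_1\oplus\dots\oplus\sigma_b$ acts on consecutive blocks.

\begin{lemma}\label{l:supply}
There is a constant $k$, depending only on $d$, such that the following hold.
\begin{enumerate}
\item[(i)] The transposition $\tau$ of $[a]\times[a]$, and the map $c\times\id$ for any $c\in\Sym(a)$, have $k$-routings in a sphere with $O(a^2)$ facets.
\item[(ii)] If $\sigma_1,\dots,\sigma_b$ have $k$-routings in spheres with $N$ facets in total, then their direct sum has an $O(1)$-routing in a sphere with $O(N)$ facets.
\item[(iii)] If $s(n)>0$ and $r=(d-1)n/2+1$, then at least $2^{-O(n)}s(n)$ elements of $\Sym(r)$ have $k$-routings in spheres with $n$ facets.
\end{enumerate}
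\end{lemma}
\begin{proof}
(i) Triangulate the boundary of the box $[0,a]^2\times[0,1]^{d-1}$ by triangulating its unit cubes in the standard way. One side of the box is an $a\times a$ array of $d$-cubes. Walks in this array give walks in the dual graph with comparable multiplicities.

A rail can run through the rows in any prescribed order. After traversing row $i$ from left to right, it returns to the entry $(i,i)$. It then follows column $i$ to the next prescribed row, and goes to the start of that row. Each row is used at most three times and each column at most once. Mark the cubes during the left-to-right traversals. A rail can run through the columns in the same way. Two such rails, with wires of length zero, give the stated permutations.

(ii) In each sphere subdivide one facet so that it contains two disjoint interior simplices. Use these to form the connected sum of the spheres in a chain. Each old facet is now a connected union of boundedly many facets, so the walks persist with bounded multiplicity. Join the end of each rail to the start of the corresponding rail of the next sphere, by a simple path through these two spheres.

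(iii) The dual graph of a sphere with $n$ facets has $r$ edges outside a spanning tree. Orient them and use them as wires. Use a contour of the tree for both rails. Mark the tails of the wires on the first rail and their heads on the second, at the first visit to each facet. This is a $k$-routing of some $\sigma\in\Sym(r)$.

The dual graph is determined by $\sigma$, the rooted plane tree, and the numbers of tails and heads at each vertex. By Lemma~\ref{l:count}, at most $2^{O(n)}$ spheres give the same $\sigma$.
\end{proof}

We enlarge $k$, if necessary, so that the elements of $\Sym(1)$ and $\Sym(2)$ have $k$-routings in $\partial\Delta^{d+1}$.

\subsection{Bounds on embeddings}

We use the following theorem. It was conjectured by Liebeck, Nikolov and Shalev, and proved by Gill, Lifshitz, Pyber and Szab\'o \cite{GLPS} and Lifshitz \cite{Lif}.
\begin{quote}
(LNS) There is an absolute constant $C$ such that, for every nonabelian finite simple group $\Gamma$ and every subset $\mathcal A\subset\Gamma$ with $|\mathcal A|\ge2$, the group $\Gamma$ is a product of at most $C\log|\Gamma|/\log|\mathcal A|$ conjugates of $\mathcal A$.
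\end{quote}

\begin{theorem}\label{t:dual}
For each $d\ge3$, and for either class of spheres, there are constants $c,C>0$ such that for all large $n$
\[
c\,\frac{n\log n}{\eta(n^2)}\ \le\ F(n)\ \le\ C\,\frac{n\log n}{\eta(\sqrt n)}.
\]
\end{theorem}
\begin{proof}
\emph{Upper bound.} Put $E=\eta(\sqrt n)$ and $a=d\lceil\sqrt n\rceil$. We first find an $r\le a$ and a set $\mathcal S\subset\Sym(r)$ with $\log|\mathcal S|\ge c_1Er$, all of whose elements have $k$-routings in spheres with $O(r)$ facets. If $E$ exceeds a suitable constant, apply Lemma~\ref{l:supply}(iii) at the size where the maximum defining $E$ is attained. Otherwise take $\mathcal S=\Sym(2)$.

Let $\mathcal S'\subset\Sym(a)$ consist of the direct sums of $\lfloor a/r\rfloor$ elements of $\mathcal S$, padded with fixed points. Then $\log|\mathcal S'|\ge c_1Ea/2$. For a suitable $g$, at least half of the elements of $g\mathcal S'$ are even. Apply (LNS) to these elements in the alternating group. We obtain a number $q=O(\log n/E)$, with $q\ge1$, and \emph{fixed} permutations $c_0,\dots,c_q$ such that every element of $\Sym(a)$ has the form
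\begin{equation}\label{e:word}
z\,c_0\,s_1\,c_1\cdots s_q\,c_q,\qquad s_i\in\mathcal S',\quad z\in\{\id,(1\,2)\}.
\end{equation}

Consider a permutation of $[a]\times[a]$ that preserves each row. Apply \eqref{e:word} in each row. The factors $c_i$ are the same in all rows, so together they form the map $\id\times c_i=\tau(c_i\times\id)\tau$. The other factors form direct sums of elements of $\mathcal S$, $\Sym(1)$ and $\Sym(2)$. By Lemmas~\ref{l:supply} and~\ref{l:draw}, our permutation is a product of $O(q)$ permutations, each of which has a wiring with $O(a^2)$ facets. The same holds, after conjugation by $\tau$, for permutations that preserve each column.

Every permutation of $[a]\times[a]$ is a product of three, which preserve rows, columns and rows respectively. This is the classical consequence of K\"onig's edge-colouring theorem used in switching networks \cite{Ben}. By Lemma~\ref{l:compose}, every element of $\Sym(a^2)$ has a wiring with $O(qa^2)=O(n\log n/E)$ facets.

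Now let a subcubic graph on $n$ vertices be given, and note that $a^2\ge3n$. Reserve three consecutive marks of the first rail for each vertex, and two consecutive marks of the second rail for each edge. Choose a permutation that sends a mark of each vertex to a mark of each incident edge. In its wiring, the corresponding paths and the rail segments within the reserved groups exhibit the graph as a minor of the 1-skeleton. A subcubic minor is a topological minor, so the upper bound follows.

\emph{Lower bound.} For large $n$ there are at least $n^{n/3}$ subcubic graphs on $n$ vertices. Write $F=F(n)$. Each of these graphs is determined by a sphere with at most $F$ facets, a subgraph of its 1-skeleton, and a set of branch vertices. Hence
\[
n^{n/3}\le F\,2^{F\eta(F)}\,2^{O(F)}\le2^{O(F\eta(F))}.
\]
By the upper bound $F\le n^2$, so $\eta(F)\le\eta(n^2)$. The lower bound follows.
\end{proof}

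The function $\eta$ is nondecreasing. So Theorem~\ref{t:dual} gives, for each $d\ge3$ and either class of spheres:
\begin{itemize}
\item The number of spheres is exponentially bounded if and only if $F(n)=\Theta(n\log n)$. Otherwise $F(n)=o(n\log n)$.
\item The number of spheres is $N^{o(N)}$ if and only if $F(n)/n\to\infty$.
\end{itemize}

\subsection{Putting the two parts together}

Let $F_5$ be the function $F$ for general triangulations of $S^5$.

\begin{theorem}\label{t:main}
The following statements are equivalent.
\begin{enumerate}
\item Every compact manifold has at most exponentially many triangulations with $N$ facets.
\item Some triangulable manifold of dimension at least five has at most exponentially many.
\item There are at most exponentially many triangulated integral homology 3-spheres with $N$ tetrahedra.
\item For every $L$, the function $g_L$ is exponentially bounded.
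\item There is a $c>0$ such that $F_5(n)\ge c\,n\log n$ for infinitely many $n$.
\end{enumerate}
Statements 1--4 remain equivalent when the exponential bound is replaced by $N^{o(N)}$. In that form they hold if and only if $F_5(n)/n\to\infty$.
\end{theorem}
\begin{proof}
Manifolds of dimension at most one are trivial, and $g_L$ is nondecreasing in $L$. So Theorem~\ref{t:universal} shows that each of the statements 1--4, in either form, is equivalent to the same bound for $t(S^5,N)$. Theorem~\ref{t:dual} with $d=5$ translates these two bounds into the stated conditions on $F_5$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} K.~Adiprasito and B.~Benedetti. A Cheeger-type exponential bound for the number of triangulated manifolds. \emph{Ann. Inst. Henri Poincar\'e D} 7 (2020), 233--247.
\bibitem{ALSY} K.~Adiprasito, M.~Lackenby, J.~Souto and G.~Yashfe. On graphs, homology bases, and triangulated homology spheres. arXiv:2509.06275.
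\bibitem{ADJ} J.~Ambj{\o}rn, B.~Durhuus and T.~Jonsson. \emph{Quantum Geometry}. Cambridge University Press, 1997.
\bibitem{BP} B.~Benedetti and M.~Pavelka. 2-LC triangulated manifolds are exponentially many. \emph{Ann. Inst. Henri Poincar\'e D} 11 (2024).
\bibitem{BZ} B.~Benedetti and G.~M.~Ziegler. On locally constructible spheres and balls. \emph{Acta Math.} 206 (2011), 205--243.
\bibitem{Ben} V.~E.~Bene\v s. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.
\bibitem{Bro} M.~Brown. A proof of the generalized Schoenflies theorem. \emph{Bull. Amer. Math. Soc.} 66 (1960), 74--76.
\bibitem{Can} J.~W.~Cannon. Shrinking cell-like decompositions of manifolds. Codimension three. \emph{Ann. of Math.} 110 (1979), 83--112.
\bibitem{CP} G.~Chapuy and G.~Perarnau. On the number of coloured triangulations of $d$-manifolds. arXiv:1807.01022.
\bibitem{CEY} P.~Collet, J.-P.~Eckmann and M.~Younan. Trees of nuclei and bounds on the number of triangulations of the 3-ball. arXiv:1204.6161.
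\bibitem{DJ} B.~Durhuus and T.~Jonsson. Remarks on the entropy of 3-manifolds. \emph{Nuclear Phys. B} 445 (1995), 182--192.
\bibitem{DP} B.~Durhuus and M.~Pavelka. Counting triangulated 3-spheres, nuclei, and polyhedra. arXiv:2611.16518.
\bibitem{GLPS} N.~Gill, N.~Lifshitz, L.~Pyber and E.~Szab\'o. Initiating the proof of the Liebeck--Nikolov--Shalev conjecture. arXiv:2408.07800.
\bibitem{Gromov} M.~Gromov. Spaces and questions. \emph{Geom. Funct. Anal.}, Special Volume (2000), 118--161.
\bibitem{HLW} S.~Hoory, N.~Linial and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43 (2006), 439--561.
\bibitem{Iw} H.~Iwaniec. On the problem of Jacobsthal. \emph{Demonstratio Math.} 11 (1978), 225--231.
\bibitem{Lif} N.~Lifshitz. Completing the proof of the Liebeck--Nikolov--Shalev conjecture. arXiv:2408.10127.
\bibitem{Mor} J.~Morgenstern. Note on a lower bound of the linear complexity of the fast Fourier transform. \emph{J. ACM} 20 (1973), 305--306.
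\bibitem{Riv} V.~Rivasseau. Spheres are rare. arXiv:1303.7371.
\bibitem{RS} C.~P.~Rourke and B.~J.~Sanderson. \emph{Introduction to Piecewise-Linear Topology}. Springer, 1972.
\bibitem{Spi} D.~A.~Spielman. Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans. Inform. Theory} 42 (1996), 1723--1731.
\bibitem{Tutte} W.~T.~Tutte. A census of planar triangulations. \emph{Canad. J. Math.} 14 (1962), 21--38.
\end{thebibliography}

\end{document}
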